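\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{example}[thm]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\D}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\g}{\mathfrak g}
\newcommand{\uu}{\mathfrak u}
\newcommand{\bb}{{\boldsymbol\beta}}
\newcommand{\seq}{\mathrm{Seq}}
\newcommand{\SSu}{\mathrm{SS}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\RInd}{RInd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
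\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\head}[1]{\vspace{0.2in}\noindent{\bf #1.}}

\title{Endoscopy for quivers and\\ Khovanov--Lauda--Rouquier algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that admissible twisted $D$-modules on the representation spaces of any
loop-free quiver are governed by the Khovanov--Lauda--Rouquier algebras of the
integral root subsystem. Simple modules match the canonical basis of this subsystem,
which gives the dimensions of all finite-dimensional irreducible representations of
quantized quiver varieties at every value of the parameter.
\end{abstract}

\head{Integral roots and algebras $R(\nu)$}
Let $Q$ be a finite quiver without loops, with vertex set $I$. Put
$$\alpha\cdot\beta=\sum_i\alpha_i\beta_i,\qquad
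\langle\alpha,\beta\rangle=\alpha\cdot\beta-\sum_{i\to j}\alpha_i\beta_j,\qquad
(\alpha,\beta)=\langle\alpha,\beta\rangle+\langle\beta,\alpha\rangle .$$
Fix $\lambda\in\C^I$. Let $\Phi$ be the set of real roots $\beta$ of the Kac--Moody
algebra of $Q$ with $\lambda\cdot\beta\in\Z$, and $\Phi^+$ its positive part. By the
theory of reflection subgroups \cite{Deo,Dy} there is a subset $\Pi\subset\Phi^+$ such that
\begin{itemize}
\item $(\beta,\beta')\le 0$ for distinct $\beta,\beta'\in\Pi$,
\item $\Phi$ is the orbit of $\Pi$ under the group generated by the reflections in $\Pi$,
\item every element of $\Phi^+$ is a sum of elements of $\Pi$.
\end{itemize}
Thus $\Pi$ is a symmetric Cartan datum, which we call \emph{integral}. It may be infinite
and linearly dependent, but only finitely many of its elements lie below a given
$\nu\in\N[I]$.

\begin{lem}\label{indec}
No element of $\Pi$ is a sum of two or more elements of $\Phi^+$.
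\end{lem}
\begin{proof}
Such a $\beta$ would be a sum of other elements of $\Pi$, forcing $(\beta,\beta)\le0$.
\end{proof}

Let $\mathbf f$ be the $\Z[q,q^{-1}]$-form of the half quantum group of $\Pi$, with
generators $F_\beta$, canonical basis $\mathbf B$, and bilinear form normalized by
$(F_\beta,F_\beta)=(1-q^2)^{-1}$, see \cite{Lus2,KL2}. We grade it by $\N[I]$. Write
$\seq(\nu)$ for the set of words $\bb=\beta_1\dots\beta_s$ in $\Pi$ with sum $\nu$, and
$F_\bb=F_{\beta_1}\cdots F_{\beta_s}$.

Order $\Pi$ arbitrarily. The algebra $R(\nu)$ consists of the operators on
$\bigoplus_{\bb\in\seq(\nu)}\C[x_1,\dots,x_s]$ generated by the projections $1_\bb$, the
dots $x_k$ and the crossings
\begin{equation}\label{polrep}
\psi_k1_\bb=\begin{cases}
(x_k-x_{k+1})^{-1}(1-s_k)&\text{if }\beta_k=\beta_{k+1},\\
s_k&\text{if }\beta_k<\beta_{k+1},\\
(x_k-x_{k+1})^{-(\beta_k,\beta_{k+1})}s_k&\text{if }\beta_k>\beta_{k+1},
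\end{cases}
\end{equation}
where $s_k$ exchanges both letters and variables. It is a finite direct sum of
Khovanov--Lauda--Rouquier algebras of $\Pi$. For simply-laced $\Pi$ these are the algebras
$R_\tau$ of \cite{KL2} with all $\tau_{ij}=1$. A dot has degree $2$. The space
$1_{\bb'}R(\nu)1_\bb$ is free over the dots, with one generator $\psi_w$ for each
permutation $w$ taking $\bb$ to $\bb'$, of degree
$$\deg w=-\sum_{a<b,\ w(a)>w(b)}(\beta_a,\beta_b).$$

\begin{prop}[\cite{KL1,KL2,Ro,VV}]\label{VV}
The Grothendieck group of finitely generated graded projective modules over
$\bigoplus_\nu R(\nu)$ is isomorphic to $\mathbf f$, as an algebra with a bilinear form,
with $R(\nu)1_\bb$ going to $F_\bb$. The self-dual indecomposable projectives go to the
elements of $\mathbf B$.
\end{prop}

\head{Admissible modules}
For $\nu\in\N[I]$ let $E=E_\nu$ be the space of representations of $Q$ of dimension $\nu$
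and $G=G_\nu=\prod_i GL(\nu_i)$. We identify characters of $G$ with $\Z^I$, and
$\lambda$ with the character $\xi\mapsto\sum\lambda_i\tr\xi_i$ of $\g$.
Let $\D$ be the algebra of differential operators on $E$. It is generated by
$Y=E\oplus E^*$, and we always use the Bernstein filtration, with $\gr\D=S=\C[T^*E]$.
For $\xi\in\g$ let $\xi_E\in\D$ be its vector field. The symbols $\mu_\xi$ of these
fields form the moment map $\mu$.

By a \emph{module} we mean a $\D$-module $M$ with a compatible rational $G$-action such
that $\xi_Em=\xi\cdot m+\lambda(\xi)m$. Complexes and the groups $\Ext^*$ are taken in the
derived category of $\lambda$-twisted $D$-modules on the stack $E/G$, see \cite{BLu,DG}.
For a dominant weight $\chi$ put $M_\chi=\Hom_G(V_\chi,M)$, and call $\chi$ a \emph{type}
of $M$ if $M_\chi\ne0$. The functor $M\mapsto M_\chi$ is represented by a projective
module $\cP_\chi$, a quotient of $\D\otimes V_\chi$. Hence it is a bijection from simple
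modules having the type $\chi$ to simple modules over $\End(\cP_\chi)^{\rm op}$.

A finitely generated module $M$ is \emph{admissible} if all $M_\chi$ are
finite-dimensional. Choose a $G$-stable good filtration. The support $\SSu(M)$ of $\gr M$ is a
coisotropic cone, and all $\mu_\xi$ annihilate $\gr M$. Admissibility says that the
$G$-invariant functions are constant on $\SSu(M)$, that is, $\SSu(M)$ lies in Lusztig's
nilpotent variety $\Lambda$. Since $\Lambda$ is Lagrangian \cite[\S12]{Lus1}, an admissible
module is holonomic and $\SSu(M)$ is a union of components of $\Lambda$. Let $\cK_\nu$ be
the Grothendieck group of admissible modules, tensored with $\Q$.

For $\lambda=0$ Lusztig builds admissible modules by induction from the simple roots of
$Q$. For general $\lambda$ there may be no nonzero modules in these dimensions. We will find
a replacement $C_\beta$ for each $\beta\in\Pi$ and recover $R(\nu)$ from the $C_\beta$.
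The main results are Theorems~\ref{main} and~\ref{char} and Corollary~\ref{dims}.

For a component $Z$ of $\Lambda$ let $\Sigma(Z)$ be the cone spanned by the highest
weights of $\C[Z]$. The highest weight vectors span a finitely generated domain. So
$\Sigma(Z)$ is convex and rational polyhedral, and each of its rational points has a positive
multiple which is a highest weight of $\C[Z]$. Let $\Sigma(M)$ be the union of the
$\Sigma(Z)$ over the components of $\SSu(M)$.

\begin{lem}\label{cone}
Let $M$ be admissible. Its types lie within a bounded distance of $\Sigma(M)$. For each
component $Z$ of $\SSu(M)$ there is a weight $\varphi$ with
$\dim M_{\chi+\varphi}\ge\dim\C[Z]_\chi$ for all dominant $\chi$.
\end{lem}
\begin{proof}
The module $\gr M$ has a finite filtration by quotients of modules $\C[Z]\otimes V$ with
$\dim V<\infty$, which gives the first claim. It also has a nonzero equivariant quotient
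that is torsion-free over $\C[Z]$. Multiply a highest weight vector of this quotient by the
highest weight vectors of $\C[Z]$.
\end{proof}

The same definitions apply to products of the spaces $E_\nu$.

\begin{lem}\label{prod}
A simple admissible module on a product is an external product of simple admissible
modules.
\end{lem}
\begin{proof}
Let $\chi=(\chi_1,\chi_2)$ be a type of $M$. Then $M_\chi$ is a finite-dimensional simple
module over $\End(\cP_{\chi_1})^{\rm op}\otimes\End(\cP_{\chi_2})^{\rm op}$, hence a tensor
product. Let $M_1,M_2$ be the simple modules corresponding to the factors. By Schur's lemma
$M_1\boxtimes M_2$ is simple. It has the same $\chi$-component as $M$, so it is $M$.
\end{proof}

\head{Induction and restriction}
Identify weights and coweights of $G$ by the standard inner product, written
$\chi\cdot\gamma$. A dominant cocharacter $\gamma$ splits $\nu=\nu_1+\dots+\nu_s$ according
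to its eigenspaces, listed by decreasing weight. It also splits $E=E_+\oplus E_0\oplus E_-$
and $Y=Y_+\oplus Y_0\oplus Y_-$. Let $L=\prod G_{\nu_a}$ be its centralizer, and $P$ the
parabolic subgroup whose nilradical $\uu$ has \emph{negative} $\gamma$-weights. Put
$d=\dim\uu$ and $E_{\le}=E_0\oplus E_-$, and consider
$$E_0/L\xleftarrow{\ \varpi\ }E_{\le}/P\xrightarrow{\ p\ }E/G .$$
Using for shifts the conventions of equivariant constructible complexes, set
$$\Ind^0=p_*\varpi^*,\qquad \Ind=\Ind^0[\dim E_-+d],$$
and let $\Res$ be the right adjoint of $\Ind$. These functors preserve bounded holonomic
complexes, and induction is transitive.

We need their standard algebraic description. The subalgebra $\D_{\le}$ generated by
$Y_0\oplus Y_-$ maps onto $\D(E_0)$. For a module $N$ on $E_0$ put
$$\Delta(N)=\D\otimes_{\D_\le}(N\otimes\det E_+)\cong\Sym Y_+\otimes N\otimes\det E_+ .$$
This is the pullback of $N$ to $E_\le$, pushed into $E$. Then $\Ind N$ is the de Rham
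cohomology along $G/P$ of $G\times_P\Delta(N)$, shifted by $[d]$. The $j$-th term of the
de Rham complex contributes
\begin{equation}\label{ind}
\RInd_P^G\big(\textstyle\bigwedge^j\uu\otimes\Delta(N)\big)[d-j],
\end{equation}
where $\RInd$ is derived induction of rational representations. By adjunction, $\Res M$ is
the Koszul complex
\begin{equation}\label{res}
\Res M=\Hom(\textstyle\bigwedge^\bullet Y_-,M)\otimes(\det E_+)^{-1}[d].
\end{equation}

Call $\chi\cdot\gamma$ the \emph{level} of a weight $\chi$. Let $\eta$ be the character
$(\det\uu\otimes\det E_+)^{-1}$ of $L$. Since $\gamma$ acts trivially on $E_0$, all weights
of a module on $E_0$ have level $-\lambda(\gamma)$. Put
$\ell=-\lambda(\gamma)-\eta\cdot\gamma$. For an $L$-dominant $\chi$ put
$$T_\chi(M)=\RHom_P(V^L_{\chi+\eta},\Res M).$$

\begin{lem}\label{bottom}
The functors $\Ind$ and $\Res$ preserve complexes with admissible cohomology. Moreover:

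(a) All types of the cohomology of $\Ind N$ have level at least $\ell$. For dominant $\chi$
of level $\ell$ we have $H^j(\Ind N)_\chi\cong H^j(N)_{\chi+\eta}$.

(b) For a module $M$, the complex $T_\chi(M)$ has a finite filtration with subquotients
$\RHom_G\big(\RInd_P^G(V_\chi^L\otimes\bigwedge^jY_-),M\big)[-j]$.

(c) There is a spectral sequence from
$\Hom_L(V^L_{\chi+\eta},H^i(\uu)\otimes H^j\Res M)$ to $T_\chi(M)$. In particular
$T_\chi(M)$ vanishes if $\chi$ has level below $\ell$, and equals $(\Res M)_{\chi+\eta}$
if $\chi$ has level $\ell$.
\end{lem}
\begin{proof}
(a) We may assume that $N$ is a module. The $L$-types of
$\bigwedge^j\uu\otimes\Delta(N)$ have level at least $\ell$, with equality exactly on
$\det\uu\otimes N\otimes\det E_+$. By Bott's theorem, $\RInd V^L_\chi$ is $V_\chi$ if
$\chi$ is dominant. Otherwise it is zero or a shift of some $V_{\chi'}$ of strictly larger
level. Now use \eqref{ind}. Each $G$-type comes from finitely many $L$-types, and the level
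bounds the degree in $\Sym Y_+$, so admissibility is preserved.

(b) By Serre duality on $G/P$, the functor $\RInd_P^G(-\otimes\det\uu)[d]$ is left adjoint
to restriction to $P$. Apply this to the terms of \eqref{res}.

(c) The cohomology of $\Res M$ has a single level, so $\uu$ acts trivially on it. This gives
the spectral sequence, and $H^i(\uu)$ has positive levels for $i>0$. Together, (b) and (c)
show that $\Res$ preserves admissibility.
\end{proof}

Thus $\Ind$ makes $\cK=\bigoplus_\nu\cK_\nu$ an associative algebra.

\head{Unstable modules}
Let $\theta\in\Z^I$ satisfy $\theta\cdot\nu=0$. A point of $T^*E$ is
\emph{$\theta$-semistable} if some semi-invariant function of weight $k\theta$, $k>0$, does
not vanish at it. An admissible module $M$ is $\theta$-semistable if $\SSu(M)$ contains such
a point, that is, if $\theta\in\Sigma(M)$. Otherwise it is $\theta$-unstable.

\begin{prop}\label{unstable}
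The class of a simple $\theta$-unstable admissible module lies in
$$\mathcal J_\theta=\sum_{\theta\cdot\nu'<0}\cK_{\nu'}\,\cK_{\nu-\nu'} .$$
\end{prop}
\begin{proof}
The distance $r(M)$ from $\theta$ to $\Sigma(M)$ takes finitely many values, and we use
descending induction on it. Let $M$ be simple with $r=r(M)>0$. Choose a point
$\pi\in\Sigma(M)$ nearest to $\theta$ and put $\gamma=\pi-\theta$. Since $\pi$ is the
projection of $\theta$ to a rational convex cone, it is rational, and
$$\pi\cdot\gamma=0,\qquad\theta\cdot\gamma=-r^2 .$$
Rescale $\theta$ so that $\pi$ is integral. Then $\gamma$ is a dominant cocharacter and $\pi$
is a character of its centralizer $L$. If $\varphi$ is $L$-dominant, then $k\pi+\varphi$ has
the same level as $\varphi$ and is dominant for $k\gg0$.

Call $\varphi$ \emph{recurrent} for $M'$ if $M'_{k\pi+\varphi}\ne0$ for infinitely many
$k>0$. By Lemma~\ref{cone}, $\pi\in\Sigma(M')$ if and only if some weight is recurrent. We
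claim that the following hold for every admissible $M'$ with $r(M')\ge r$.
\begin{itemize}
\item[(i)] If $\pi\in\Sigma(M')$, then some recurrent weight has level $\ell$.
\item[(ii)] For $L$-dominant $\varphi$ of level $\ell$ and $k\gg0$, the complex
$(\Res M')_{k\pi+\varphi+\eta}$ is isomorphic to $M'_{k\pi+\varphi}$, placed in degree $0$.
\end{itemize}
By Lemma~\ref{cone} there is a constant $c$ such that each type $k\pi+\varphi$ of $M'$
satisfies $|k\gamma+\varphi|=|k\pi+\varphi-k\theta|\ge kr-c$. Letting $k\to\infty$ gives
$\varphi\cdot\gamma\ge-cr$ for recurrent $\varphi$. Let $m$ be the least level of a recurrent
weight, with $m=\infty$ if there is none. Suppose that $\varphi$ is $L$-dominant of level at
most $m$. For $k\gg0$, the terms with $j>0$ in Lemma~\ref{bottom}(b) are built from spaces
$M'_{k\pi+\varphi'}$ for finitely many $\varphi'$ of level less than $m$. These vanish, so
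\begin{equation}\label{one}
T_{k\pi+\varphi}(M')\cong M'_{k\pi+\varphi}\qquad(k\gg0).
\end{equation}
Suppose $m<\infty$ and take $\varphi$ recurrent of level $m$. By Lemma~\ref{bottom}(c) we get
$m\ge\ell$. The spectral sequence also gives a $\varphi'$ of level $\ell$ with
$(\Res M')_{k\pi+\varphi'+\eta}\ne0$ for infinitely many $k$. By \eqref{one}, $\varphi'$ is
recurrent, so $m=\ell$. This proves (i). In all cases $m\ge\ell$, so (ii) follows from
\eqref{one}.

Now let $X=\Ind\Res M$, with counit $\epsilon\colon X\to M$. By Lemma~\ref{bottom}(a), the
cones $\Sigma$ of the composition factors of the cohomology of $X$ lie in the half-space of
non-negative level. This half-space is at distance $r$ from $\theta$, and $\pi$ is its only
nearest point. So (i) and (ii) apply to these factors.

Fix an $L$-dominant $\varphi$ of level $\ell$, let $\chi=k\pi+\varphi$ with $k\gg0$, and put
$\Psi=(\Res-)_{\chi+\eta}$. By (ii) and Lemma~\ref{bottom}(a),
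$$\dim H^j\Psi(X)=\dim H^j(X)_\chi=\dim H^j\Psi(M).$$
The map $\Res(\epsilon)$ is split surjective, as for any adjunction, so $\Psi(\epsilon)$ is an
isomorphism. By (ii) and (i), no composition factor $M'$ of the cohomology of the cone of
$\epsilon$ has $\pi\in\Sigma(M')$. Such an $M'$ differs from $M$, so it is a factor of $X$,
and therefore $r(M')>r$.

By induction, $[M]-[X]\in\mathcal J_\theta$. Since $\theta\cdot\gamma<0$, we have
$\theta\cdot(\nu_1+\dots+\nu_a)<0$ for some $a$. Hence $[X]\in\mathcal J_\theta$ by
Lemma~\ref{prod} and transitivity.
\end{proof}

Conversely, Lemma~\ref{bottom}(a) shows that $\mathcal J_\theta$ is spanned by classes of
$\theta$-unstable modules, but we will not need this.

\head{Semistable modules}
Let $\nu\neq0$. From now on $\theta$ is \emph{generic for $\nu$}: for $0\le\nu'\le\nu$, the
number $\theta\cdot\nu'$ vanishes exactly when $\nu'$ is proportional to $\nu$. Points of
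$\mu^{-1}(0)$ are modules over the preprojective algebra. We use the following facts about
them.
\begin{itemize}
\item A semistable point has a filtration by stable modules whose dimension vectors are
proportional to $\nu$. Points with closed orbit in the semistable locus are direct sums of
such modules \cite{Ki}.
\item For modules $B,B'$ of dimensions $\beta,\beta'$ we have \cite{CB1}
\begin{equation}\label{CB}
\dim\Ext^1(B,B')=\dim\Hom(B,B')+\dim\Hom(B',B)-(\beta,\beta').
\end{equation}
Also $\Ext^1(y,y)=\ker d\mu_y/\g y$.
\item The dimension vector of a stable module is a root. A positive real root $\beta$ is the
dimension vector of a stable module when $\theta$ is generic for $\beta$ \cite{CB2,BS}.
\end{itemize}

\begin{lem}\label{sections}
Let $U\subset T^*E$ be the $\theta$-semistable locus and $M$ a simple $\theta$-semistable
admissible module. Then $\dim M_\chi\le\dim\Gamma(U,\gr M)_\chi$ for all $\chi$.
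\end{lem}
\begin{proof}
Let $F$ be the good filtration and $t\subset\gr M$ the submodule supported outside $U$. Let
$F'_j$ consist of the elements of $F_{j+1}$ whose symbol lies in $t_{j+1}$. This is again a
good $G$-stable filtration. The natural map $\gr^FM\to\gr^{F'}M$ has kernel $t$ and is an
isomorphism over $U$. Iterate, and let $F^\infty$ be the union of the resulting filtrations.
Then $\gr^\infty M$ embeds in $\Gamma(U,\gr M)$ and contains $\gr M/t\ne0$. Hence
$\bigcap_jF^\infty_j$ is a proper submodule of $M$, so it is zero. Therefore
$\dim M_\chi=\dim(\gr^\infty M)_\chi$.
\end{proof}

\begin{prop}\label{imag}
If $(\nu,\nu)\le0$, every simple admissible module is $\theta$-unstable or
$(-\theta)$-unstable.
\end{prop}
\begin{proof}
Suppose $M$ is semistable for both. Since $\SSu(M)\subset\Lambda$, the quotient of the
$\theta$-semistable part of the support of $\gr M$ is a projective scheme. The spaces
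$\Gamma(U,\gr M)_{\varphi-k\theta}$, for fixed $\varphi$ and $k>0$, are sections of negative
twists of finitely many coherent sheaves on it. Their dimensions are therefore bounded.
By Lemma~\ref{sections}, so are those of $M_{\varphi-k\theta}$.

Let $Z$ be a component of $\SSu(M)$ with $-\theta\in\Sigma(Z)$. By Lemma~\ref{cone},
$\dim\C[Z]_{-k\theta}$ is bounded. Choose a semi-invariant of weight $-k\theta$, $k>0$, that is
nonzero on $Z$, and let $U'\subset T^*E$ be its non-vanishing locus. Then all invariant
functions on $U'$ are constant on $Z\cap U'$. Pick $y\in Z\cap U'$ with closed orbit in $U'$,
and let $H$ be its stabilizer.

Since $G$ is reductive, each $H$-invariant covector at $y$ that vanishes on $\g y$ is the
differential of an invariant function on $U'$ vanishing at $y$. These functions vanish on the
coisotropic variety $Z\cap U'$, and so do their Poisson brackets. It follows that the
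symplectic form vanishes on $(\ker d\mu_y)^H$. This space surjects onto the symplectic space
$\Ext^1(y,y)^H$, which must then be zero. So a stable summand $B$ of $y$ has
$\Ext^1(B,B)=0$. By \eqref{CB} its dimension vector has square $2$. But it is proportional to
$\nu$, a contradiction.
\end{proof}

\begin{prop}\label{real}
If $(\nu,\nu)>0$, there is at most one simple $\theta$-semistable admissible module. If it
exists, then $\nu=n\beta$ with $\beta\in\Phi^+$, and one of its types is a character of $G$.
\end{prop}
\begin{proof}
Let $M$ be such a module. A stable module $B$ of dimension $\beta$ proportional to $\nu$ has
$0<(\beta,\beta)\le2$ by \eqref{CB}. So $\beta$ is a real root, it is indivisible, and
$\nu=n\beta$. Again by \eqref{CB}, $B$ is unique and has no self-extensions. Hence
$\mu^{-1}(0)\cap U$ is, as a scheme, the orbit $O$ of $y=B^{\oplus n}$, with stabilizer
$H=GL(n)$. The restriction of $\gr M$ to $U$ is an equivariant vector bundle on $O$.

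We claim that $H$ acts on its fibre by scalars. Let $\xi_1,\xi_2,\dots$ be a basis of a
complement to $\mathfrak h$ in $\g$. The functions $\mu_{\xi_j}$ have independent
differentials at $y$ and generate the ideal of $O$ there. For $\xi\in\mathfrak h$ we can thus
write $u\mu_\xi=\sum a_j\mu_{\xi_j}$, with $u,a_j\in S$ homogeneous of one degree $e$ and
$u(y)\neq0$. Differentiating at $y$ gives $a_j(y)=0$. Lift $u,a_j$ to elements
$\hat u,\hat a_j\in\D$ of the same degree and parity. Then
$\hat b=\hat u\,\xi_E-\sum\hat a_j(\xi_j)_E$ has degree at most $e$; let $b$ be its symbol in
degree $e$. Apply $\hat b$ to an element of $M$, use $\xi_E=\xi+\lambda(\xi)$, pass to
symbols, and evaluate at $y$. We find that $\xi$ acts on the fibre by
$b(y)/u(y)-\lambda(\xi)$, as claimed.

The scalars of $G$ act on $M$ with weight $-\lambda\cdot\nu$. So $H$ acts on the fibre by
$\det^{-\lambda\cdot\beta}$, and $\lambda\cdot\beta\in\Z$. Choose a character $\kappa$ of $G$
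with $\kappa\cdot\beta=-\lambda\cdot\beta$. Then $\gr M$ has a nonzero section of weight
$\kappa$ over $U$. Multiplying by a high power of a semi-invariant shows that
$\kappa+k\theta$ is a type of $M$ for all sufficiently divisible $k>0$.

If there were two non-isomorphic modules $M,M'$ as in the statement, then
$\cP_{\kappa+k\theta}$ would surject onto $M\oplus M'$ for suitable $k$. This is impossible:
$\gr\cP_{\kappa+k\theta}$ is a quotient of $S/(\mu)$, so it has multiplicity at most one
along $O$.
\end{proof}

Induction on $\nu$ and Propositions~\ref{unstable}, \ref{imag}, \ref{real} give the
following.

\begin{cor}\label{support}
If $\cK_\nu\ne0$, then $\nu$ is a sum of elements of $\Phi^+$.
\end{cor}

\head{Cuspidal modules}
Let $\beta\in\Pi$ and $G=G_\beta$. Since $\beta$ is indivisible, we can fix a character taking
the scalar $z$ to $z$. Its kernel $\bar G$ gives a splitting $G=\Gm\times\bar G$. Let
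$x\in H^2(BG)$ be its Chern class.

\begin{prop}\label{cusp}
There is a unique simple admissible module $C_\beta$ of dimension $\beta$. It has the
following properties.

(a) $\Res C_\beta=0$ for every non-trivial splitting of $\beta$.

(b) As a representation of $G$, it is induced from the character $z^{-\lambda\cdot\beta}$ of
the scalars.

(c) $\Ext^*(C_\beta,C_\beta)=\C[x]$, and $H^*(BG)$ acts through restriction to the scalars.
\end{prop}
\begin{proof}
By Lemmas~\ref{indec}, \ref{prod} and Corollary~\ref{support}, a non-trivial splitting of
$\beta$ carries no nonzero admissible modules. This proves (a). It also gives
$\mathcal J_\theta=0$, so uniqueness follows from Propositions~\ref{unstable}
and~\ref{real}.

The semistable part of $\mu^{-1}(0)$ is a free orbit $O$ of $\bar G$. It is the non-vanishing
locus in $\mu^{-1}(0)$ of a homogeneous semi-invariant $g$. Choose $\kappa$ with
$\kappa\cdot\beta=-\lambda\cdot\beta$. Let $\mathbf P$ be the complex on $E/\bar G$ with
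$\RHom(\mathbf P,X)=X_\kappa$. Its underlying complex is the Koszul complex
$\D\otimes\bigwedge^\bullet\bar\g$ of the operators $\xi_E-\lambda(\xi)-\kappa(\xi)$, and
$H^0(\mathbf P)=\cP_\kappa$. Their symbols form a regular sequence along $O$ and cut out $O$.
So $\cP_\kappa$ has multiplicity one along $O$, the other cohomology modules have multiplicity
zero, and $(\gr\cP_\kappa)[g^{-1}]=\C[O]\otimes\kappa$.

We microlocalize $\cP_\kappa$ at $g$. Take its Rees module, reduce modulo $\hbar^n$, and invert
a semi-invariant lift of $g$, whose powers form an Ore set modulo $\hbar^n$. The result is flat
over $\C[\hbar]/\hbar^n$, with reduction $\C[O]\otimes\kappa$, so its isotypic components are
free of finite rank. Take the graded inverse limit in each isotypic component and set
$\hbar=1$. We obtain a filtered module $C$ with
$$\gr C=\C[O]\otimes\kappa .$$
It satisfies (b), and its finitely generated submodules are admissible. Hence a simple
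admissible module $C_\beta$ exists, and all composition factors of these submodules are
$C_\beta$. By Proposition~\ref{real}, some character of $G$ is a type of $C_\beta$. This
character occurs only once in $C$, so $C=C_\beta$.

Let $N$ be a finitely generated module such that $g$ is nilpotent on $\gr N$. We claim that
$\Ext^*(N,C)=0$. Lift a finite equivariant graded free resolution of $\gr N$ to a filtered
resolution of $N$ by modules $\D\otimes V_j$. Equivariant homomorphisms from it to $C$ form a
finite-dimensional filtered complex. The associated graded complex computes
$\Ext_S^*(\gr N,\gr C)^G$, which vanishes because $g$ is invertible on $\gr C$. So
$\Ext^*_\D(N,C)^G=0$. The connected group $G$ acts trivially on $\Ext^*_\D(N,C)$, so this
space is zero, and then so are the equivariant Ext groups, for $G$ and for $\bar G$.

The generator of $C_\kappa$ gives a map $\mathbf P\to C$, surjective on $H^0$. The cohomology
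modules of its cone have multiplicity zero along $O$, so the claim applies to them. Therefore
on $E/\bar G$ we have $\RHom(C,C)=\RHom(\mathbf P,C)=C_\kappa=\C$. Since
$E/G=B\Gm\times E/\bar G$, this proves (c).
\end{proof}

\head{The extension algebra}
For $\bb\in\seq(\nu)$ put $C_\bb=C_{\beta_1}\boxtimes\dots\boxtimes C_{\beta_s}$ and
$\cL_\bb=\Ind C_\bb$. Define
$$\cE(\nu)=\bigoplus_{\bb,\bb'\in\seq(\nu)}\Ext^*(\cL_\bb,\cL_{\bb'}).$$
The ring $\Ext^*(C_\bb,C_\bb)=\C[x_1,\dots,x_s]$ acts on $\cL_\bb$, so each summand is a
bimodule over polynomial rings.

\begin{lem}\label{mackey}
The bimodule $\Ext^*(\cL_\bb,\cL_{\bb'})$ has a filtration indexed by the permutations $w$
taking $\bb$ to $\bb'$. The subquotient for $w$ is free of rank one on each side, on a generator
of degree $\deg w$, and the two actions differ by $w$.
\end{lem}
\begin{proof}
We follow the proof of the Mackey formula in \cite[Chapters 9, 13]{Lus2}. The group in question is
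$\Ext^*(C_\bb,\Res\Ind C_{\bb'})$. By base change, $\Res\Ind C_{\bb'}$ is computed on the stack
of representations with two flags. Stratify this stack by relative position. The strata are
indexed by matrices $(\nu_{ab})$ of dimension vectors with row sums $\beta_a$ and column sums
$\beta'_b$, and each is an iterated vector bundle stack over
$\prod E_{\nu_{ab}}/G_{\nu_{ab}}$. Up to a shift, a stratum contributes the complex obtained by
restricting each $C_{\beta'_b}$ along its column and then inducing along the rows.

By Proposition~\ref{cusp}(a) this is zero unless every column has just one nonzero entry. By
Lemma~\ref{indec} the same then holds for the rows, so the stratum comes from a permutation
$w$. It contributes a shift of $C_\bb$. In the count of dimensions giving the shift, a pair of
letters $\beta,\beta'$ inverted by $w$ contributes
$-\langle\beta,\beta'\rangle-\langle\beta',\beta\rangle$, and any other pair contributes $0$. So the
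contribution is $C_\bb[-\deg w]$. On this stratum the subquotients of the two flags are
identified by $w$, and so are their Chern classes.

Put $n(\bb)=\sum_{a<b}\langle\beta_a,\beta_b\rangle$. Then $\deg w\equiv n(\bb)-n(\bb')$
modulo $2$, independently of $w$. By Proposition~\ref{cusp}(c), all connecting homomorphisms
vanish for parity reasons.
\end{proof}

\begin{prop}\label{klr}
There are isomorphisms of graded algebras $R(\nu)\cong\cE(\nu)$ which take $1_\bb$ to the
identity of $\cL_\bb$ and take juxtaposition of diagrams to induction.
\end{prop}
\begin{proof}
We work with the shifts $\cL^0_\bb=\Ind^0C_\bb$. Since $\dim E_-+d\equiv n(\bb)$ modulo $2$, all
extensions between them have even degree, and induction of morphisms involves no signs. Degrees
quoted below refer to the $\cL_\bb$. We treat one rearrangement class of words at a time.

Let $K=\C(x_1,\dots,x_s)$. After tensoring with $K$, the filtration of Lemma~\ref{mackey} splits,
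since its subquotients become distinct one-dimensional eigenspaces. It follows that symmetric
polynomials are central in $\cE=\cE(\nu)$, and that $\cE$ embeds in its localization
$\cE_K=K\otimes_{\C[x]}\cE$.

\emph{Intertwiners.} Let $i\colon E_0/L\to E_\le/P$ be the section of $\varpi$ given by direct
sum, and $\sigma=p\circ i$. Adjunction gives a natural map
$$\iota\colon\Ind^0N=p_*\varpi^*N\longrightarrow p_*i_*i^*\varpi^*N=\sigma_*N,$$
compatible with induction in stages. The map $i$ is the zero section
$E_0/L\to E_\le/L$ followed by the affine bundle $E_\le/L\to E_\le/P$. So the cone of $\iota$
is a direct image from the complement of the zero section, where the Euler class of $E_-$
vanishes. By Proposition~\ref{cusp}(c), this class acts on $C_\bb$ as a nonzero multiple of a product of
differences $x_a-x_b$. Hence for any bounded holonomic $X$ the map
$$\Ext^*(X,\cL^0_\bb)\longrightarrow\Ext^*(X,\sigma_*C_\bb)$$
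becomes an isomorphism once these differences are inverted.

Direct sum is commutative, so permutations give isomorphisms
$w\colon\sigma_*C_\bb\to\sigma_*C_{w\bb}$ which compose as permutations do. There are thus unique
elements $u_w$ of the localized algebra with $\iota\,u_w=w\,\iota$. By uniqueness,
$$u_wu_{w'}=u_{ww'},\qquad u_wf=w(f)u_w\quad(f\in K).$$
By Lemma~\ref{mackey} the $u_w$ are a $K$-basis of $\cE_K$. So $\cE_K$ acts faithfully on
$\bigoplus_\bb K$, with $u_w$ acting as $w$. By naturality of $\iota$, the element $u_{s_k}$ is
induced from the element $u$ for the two-letter word $\beta_k\beta_{k+1}$. The latter is
defined after inverting only $t=x_1-x_2$.

\emph{Two distinct letters.} Let $m=-(\beta,\beta')$. The extensions from $\cL_{\beta\beta'}$ to
$\cL_{\beta'\beta}$ and back are free of rank one, on generators $\psi,\psi'$ of degree $m$.
Write $u=h\psi$ and $u'=h'\psi'$ with $h,h'\in\C[x_1,x_2,t^{-1}]$. The product $\psi'\psi$ is a
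polynomial of degree $m$ in the dots. Since $u'u=1$, all of $h,h',\psi'\psi$ are units of
$\C[x_1,x_2,t^{-1}]$. After rescaling $\psi$ and $\psi'$, we get $\psi=t^au$ and
$\psi'=\pm t^{m-a}u'$ for some integer $a$, and the sign can be chosen at will.

\emph{Two equal letters.} The algebra $\Ext^*(\cL_{\beta\beta},\cL_{\beta\beta})$ is free over
$\C[x_1,x_2]$ on $1$ and an element $\psi$ of degree $-2$. For degree reasons $\psi^2=0$. Write
$\psi=a+bu$ with $a,b\in K$ homogeneous and $b\ne0$. Expanding $u$ in the basis $1,\psi$ shows
that $b^{-1}\in\C[x_1,x_2,t^{-1}]$. The element $x_1\psi-\psi x_2=at$ is a constant. The
equation $\psi^2=0$ gives $b\,s_1(b)=-a^2$, so this constant is nonzero, and we rescale it to
$1$. Now $b^{-1}s_1(b^{-1})=-t^2$, so $b^{-1}$ is a unit and $b=\pm t^{-1}$. Changing the sign of
$u$ for the pair $\beta\beta$ preserves the Coxeter relations. So we may assume
$\psi=t^{-1}(1-u)$.

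\emph{Conclusion.} Define $\psi_k\in\cE$ by inducing these two-letter elements. Rescale the
summand of $\bigoplus_\bb K$ indexed by $\bb$ by $\prod_{a<b}h_{\beta_a\beta_b}(x_a-x_b)$. Here
$h_{\beta\beta'}$ is $1$ unless $\beta<\beta'$, in which case it is a signed power of the variable,
chosen so that the crossing from $\beta\beta'$ to $\beta'\beta$ acts by $s_k$. The
operators $\psi_k$ then become those of \eqref{polrep}. So the idempotents, dots and crossings
generate a copy of $R(\nu)$ in $\cE$. It is all of $\cE$, because the graded dimensions agree by
Lemma~\ref{mackey}. Compatibility with induction holds by construction.
\end{proof}

\head{Simple modules and the canonical basis}
Write $F_\bb=\sum_{b\in\mathbf B_\nu}m_{\bb,b}(q)\,b$, and let $q$ act on complexes by the shift.

\begin{thm}\label{main}
For every loop-free quiver $Q$, every $\lambda\in\C^I$ and every $\nu\in\N[I]$, there is a
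bijection $b\mapsto M_b$ from the canonical basis $\mathbf B_\nu$ of the integral Cartan datum
to the simple admissible modules on $E_\nu$, such that
$$\cL_\bb\cong\bigoplus_bM_b^{\oplus m_{\bb,b}(q)},\qquad
\sum_jq^j\dim\Ext^j(M_b,M_{b'})=(b,b').$$
Finite direct sums of shifts of simple admissible modules are closed under induction. Their
extension algebras are Morita equivalent to $R(\nu)$, compatibly with induction, and their split
Grothendieck ring is $\mathbf f$.
\end{thm}
\begin{proof}
The $D$-module $G\times_P\Delta(C_\bb)$ on $G/P\times E$ is simple and holonomic. By Mochizuki's
theorem \cite{Mo}, its direct image to $E$ has semisimple cohomology and satisfies the hard
Lefschetz theorem. Using an equivariant ample line bundle on $G/P$, Deligne's criterion splits it
in the equivariant derived category. So $\cL_\bb$ is a sum of shifts of simple admissible
modules, with multiplicities invariant under $q\mapsto q^{-1}$.

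By Propositions~\ref{klr} and~\ref{VV}, the simple modules that occur are indexed by
$\mathbf B_\nu$, and the multiplicity of $M_b$ is $m_{\bb,b}$ up to a power of $q$. Both are
invariant under $q\mapsto q^{-1}$, so they are equal. All assertions now follow, once we show
that every simple admissible module is one of the $M_b$.

Let $\cK'\subset\cK$ be the span of the $[M_b]$. It is a subalgebra, isomorphic to $\mathbf f$
specialized at $q=-1$ and tensored with $\Q$. We prove $\cK'_\nu=\cK_\nu$ by induction on $\nu$.
The induction hypothesis gives $\mathcal J_{\pm\theta}\subset\cK'_\nu$. If $(\nu,\nu)\le0$, we
are done by Propositions~\ref{unstable} and~\ref{imag}.

If $(\nu,\nu)>0$, the only simple module that could be missing is the one in
Proposition~\ref{real}. Suppose it exists and is missing. Then $\nu=n\beta$ with
$\beta\in\Phi^+$, and all $M_b$ of weight $\nu$ are $\theta$-unstable. Hence
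\begin{equation}\label{all}
\cK'_\nu=\sum_{\theta\cdot\nu'<0}\cK'_{\nu'}\,\cK'_{\nu-\nu'} .
\end{equation}
Let $\mathfrak n$ be the positive part of the Kac--Moody algebra of $\Pi$. Twist the product of
$\cK'$ by the signs $(-1)^{\langle\nu',\nu''\rangle}$. The quantum Serre relations at $q=-1$ turn
into the classical ones, and by \cite[33.1.3]{Lus2} the twisted algebra is $U(\mathfrak n)$. The
twist does not affect \eqref{all}. Write $\mathfrak n=\mathfrak n_{<0}\oplus\mathfrak n_{\ge0}$
according to the sign of $\theta$ on the weights. By the Poincar\'e--Birkhoff--Witt theorem, the
right side of \eqref{all} lies in $\mathfrak n_{<0}U(\mathfrak n)$, which meets
$U(\mathfrak n_{\ge0})$ in zero. But $\beta$ is obtained from $\Pi$ by reflections, so it is the
weight of a real root vector $e\in\mathfrak n_{\ge0}$. Then $e^n$ is a nonzero element of
$U(\mathfrak n_{\ge0})$ of weight $\nu$. This contradicts \eqref{all}.
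\end{proof}

In other words, let $Q_\lambda$ be a quiver with vertex set $\Pi$ and with $-(\beta,\beta')$
arrows joining distinct vertices $\beta,\beta'$. Semisimple admissible complexes for
$(Q,\lambda)$ have the same extension algebras and the same induction product as Lusztig's
untwisted complexes for $Q_\lambda$.

\head{Characters}
Let $V$ be an irreducible representation of $G_\nu$ and $\bb\in\seq(\nu)$. Let
$z=(z_1,\dots,z_s)\in G_\nu$ act by the scalar $z_a$ on the $a$-th block. Denote by $c_\bb(V)$ the
constant term of
\begin{equation}\label{ct}
\tr(z^{-1}|V)\ \prod_az_a^{-\lambda\cdot\beta_a}\ \prod_{a<b}
\Big(\frac{z_a}{z_b}\Big)^{-\langle\beta_b,\beta_a\rangle}
\Big(1-\frac{z_a}{z_b}\Big)^{(\beta_a,\beta_b)},
\end{equation}
where the last factors are expanded in non-negative powers of $z_a/z_b$. At $q=-1$ the monomials
$F_\bb$ span $\mathbf f$ over $\Q$.

\begin{thm}\label{char}
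If $b\in\mathbf B_\nu$ specializes at $q=-1$ to $\sum_\bb t_\bb F_\bb$, then
$$\dim\Hom_G(V,M_b)=\sum_\bb t_\bb\,c_\bb(V).$$
\end{thm}
\begin{proof}
By Theorem~\ref{main} we have $[M_b]=\sum t_\bb[\cL_\bb]$ in $\cK_\nu$. So it suffices to show
that $c_\bb(V)$ is the Euler characteristic of $\Hom_G(V,\cL_\bb)$. For a representation $W$ write
$\Lambda_{-1}W=\sum_j(-1)^j\bigwedge^jW$. By \eqref{ind} and Frobenius reciprocity, this Euler
characteristic is the virtual dimension of
$$(-1)^d\big(V^*\otimes\Lambda_{-1}\uu^*\otimes\Lambda_{-1}\uu\otimes\Sym Y_+\otimes\det E_+
\otimes C_\bb\big)^L .$$
By Proposition~\ref{cusp}(b), $C_\bb$ is induced from the character
$\prod z_a^{-\lambda\cdot\beta_a}$ of the torus of block scalars. So we may replace $C_\bb$ by this
character and take invariants of the torus. For $a<b$, the weight $z_a/z_b$ has multiplicity
\begin{itemize}
\item $\beta_a\cdot\beta_b$ in $\uu^*$,
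\item $2\beta_a\cdot\beta_b-(\beta_a,\beta_b)$ in $Y_+$,
\item $\beta_a\cdot\beta_b-\langle\beta_b,\beta_a\rangle$ in $E_+$.
\end{itemize}
Since $(-1)^d\Lambda_{-1}\uu=\Lambda_{-1}\uu^*\otimes\det\uu$, the product of the characters is
\eqref{ct}.
\end{proof}

\head{Quantized quiver varieties}
Let $v,w\in\N^I$, and let $E_{v,w}=E_v\oplus\bigoplus_i\Hom(\C^{v_i},\C^{w_i})$. The quantized
quiver variety is the quantum Hamiltonian reduction
$$\mathcal A_\lambda(v,w)=\Big(\D(E_{v,w})\big/\D(E_{v,w})\{\xi_E-\lambda(\xi)\mid\xi\in\g_v\}
\Big)^{G_v},$$
denoted $\mathcal A^0_\lambda(v)$ in \cite{BL}. Enlarge $Q$ by a vertex $\infty$ and $w_i$ arrows
$i\to\infty$. Put $\nu=v+\infty$ and $\lambda_\infty=-\lambda\cdot v$, and form $\Pi$ and
$\mathbf B$ for the enlarged quiver. For $b\in\mathbf B_\nu$ let
$$d(b)=\sum_\bb t_\bb\,c_\bb(\C)$$
be the number in Theorem~\ref{char} for the trivial representation.

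\begin{cor}\label{dims}
For all $Q$, $v$, $w$ and $\lambda$, the finite-dimensional irreducible representations of
$\mathcal A_\lambda(v,w)$ are in bijection with the elements $b\in\mathbf B_\nu$ such that
$d(b)\ne0$. The representation attached to $b$ is $M_b^G$, and its dimension is $d(b)$.
\end{cor}
\begin{proof}
We have $E_\nu=E_{v,w}$, and $G_\nu$ is the product of $G_v$ and the scalars. The scalars act
trivially on all modules because $\lambda\cdot\nu=0$. Hence
$\mathcal A=\mathcal A_\lambda(v,w)$ equals $\End(\cP_0)^{\rm op}$, and its irreducible
representations are the nonzero spaces $M^G$ with $M$ simple. Such an $M$ is a quotient of
$\cP_0\otimes_{\mathcal A}M^G$. Each isotypic component of $\cP_0$ is finitely generated over
$\mathcal A$, by the finiteness of modules of covariants. So $M^G$ is finite-dimensional if and
only if $M$ is admissible. Apply Theorems~\ref{main} and~\ref{char}.
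\end{proof}

Let $\Gamma\subset SL_2(\C)$ be a non-trivial finite subgroup and $Q$ its affine McKay quiver. Let
$v$ be $n$ times the minimal imaginary root, and $w$ the coordinate vector of the extending vertex.
Then $\mathcal A_\lambda(v,w)$ is the spherical symplectic reflection algebra of
$S_n\ltimes\Gamma^n$, see \cite{EGGO,Lo1}. Corollary~\ref{dims} thus gives the dimensions of its
finite-dimensional irreducible representations for every $\Gamma$ and $n$, with no restriction
on $\lambda$.

\begin{example}
Suppose that $\nu=n\beta+\beta'$ with $\beta,\beta'\in\Pi$ and $(\beta,\beta')=-N$, and take
$b=F_\beta^{(n)}F_{\beta'}$. Put $k=\lambda\cdot\beta+\langle\beta',\beta\rangle$. At $q=-1$ we have
$[n]!=(-1)^{n(n-1)/2}n!$. Setting $z_{n+1}=1$, we find that $d(b)$ is the constant term of
$$\frac1{n!}\prod_{a\ne a'}\Big(1-\frac{z_a}{z_{a'}}\Big)\prod_{a=1}^n\frac{z_a^{-k}}{(1-z_a)^N}.$$
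This is the multiplicity of $\det^k$ in the $GL(n)$-module $\Sym(\C^n\otimes\C^N)$. For $k\ge0$
and $n\le N$ it is the dimension of the irreducible $GL(N)$-module with highest weight $(k^n)$.
When $Q$ is a single vertex, this agrees with the Borel--Weil theorem for a Grassmannian.
\end{example}

\head{Relation to earlier work}
For $\lambda\in\Z^I$ the complexes $\cL_\bb$ are Lusztig's \cite{Lus1}, and
Proposition~\ref{klr} is the theorem of Varagnolo--Vasserot and Rouquier \cite{VV,Ro}, anticipated in
\cite{KL1,KL2}. In that case, the statement that no other simple sheaves have nilpotent singular
support is a conjecture of Lusztig. Hennecart proved it for affine quivers \cite{He}, and a proof for
all loop-free quivers is given in \cite{SS}. Webster treated quantized quiver varieties with integral
parameters by means of a categorical action \cite{We1}.

For non-integral $\lambda$, the role of the integral roots was recognized by Bezrukavnikov and Losev
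\cite{BL}, following Etingof. They expressed the number of finite-dimensional irreducible
representations in these terms for finite type and for the affine case above, when the homological
dimension is finite. Losev extended this to all affine quivers \cite{Lo2}. Those papers count the
representations, whereas Theorems~\ref{main} and~\ref{char} determine their extension algebras and
dimensions. For cyclic $\Gamma$, character formulas were already available from category
$\mathcal O$ for cyclotomic Cherednik algebras \cite{RSVV}. Theorem~\ref{main} is a quiver analogue
of the endoscopic equivalence for Hecke categories of Lusztig and Yun \cite{LY}.

The principle behind Proposition~\ref{unstable}, that microlocally unstable modules are induced, is
due to McGerty and Nevins \cite{MN}; see also \cite[Lemma 2.55]{We2}. Our proof adapts Vogan's
bottom layer argument for lowest $K$-types \cite{Vo}, using Koszul complexes like those of \v Spenko
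and Van den Bergh \cite{SV}. The comparison of $\theta$ with $-\theta$ in Proposition~\ref{imag} is
suggested by the long wall-crossing functor of \cite{BL}.

\begin{rem}
The integral Cartan datum is always symmetric, so we obtain no geometric model for the algebras of
\cite{KL2} in non-symmetric type. We also do not prove that the dg algebra underlying $\cE(\nu)$ is
formal. Formality would upgrade Theorem~\ref{main} to an equivalence of derived categories.
\end{rem}

\end{document}
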